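\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{q}[theorem]{Question}
\newcommand{\hn}{\mathbb{H}^n}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}

\title[Bass notes of arithmetic hyperbolic manifolds]{Totally geodesic hypersurfaces and the bass notes of arithmetic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the first positive Laplace eigenvalue of closed hyperbolic manifolds of dimension $n\geq 4$. We prove that in every commensurability class of closed arithmetic manifolds of type I, these eigenvalues accumulate at every point of $[0,n-2]$. This interval is exactly the set of limits attained by covers of deep principal congruence manifolds, and double covers attain all of it. We also prescribe, in the limit, any finite number of low eigenvalues in $[\frac{2n-3}{4},n-2)$, with repetitions allowed. The manifolds are built by cutting and regluing along an almost equidistributed family of totally geodesic hypersurfaces, one hypersurface at a time.
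\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected hyperbolic manifold of dimension $n$, with Laplace eigenvalues $0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$. We assume $n\geq4$ throughout. Sarnak \cite{Sa} calls $\lambda_1(M)$ the \emph{bass note} of $M$, and poses the problem of describing the bass notes of a family of locally symmetric spaces, together with their limit points. For arithmetic surfaces, the limit points were determined by Magee \cite{Ma} and, in the closed case, by Hide--Petri \cite{HP}. We consider the problem in higher dimensions.

Fix a commensurability class of closed arithmetic hyperbolic $n$-manifolds of type I. Denote by $M(I)$ its principal congruence manifold of level $I$, and by $|I|$ the norm of the ideal $I$ (see Section~\ref{arith}).

\begin{theorem}\label{main}
Let $M_j=M(I_j)$ with $|I_j|\to\infty$. For a real number $\lambda$, the following are equivalent.
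\begin{enumerate}
\item $\lambda\in[0,n-2]$.
\item There are connected double covers $\hat M_j\to M_j$ with $\lambda_1(\hat M_j)\to\lambda$.
\item There are connected finite covers $\hat M_j\to M_j$ with $\lambda_1(\hat M_j)\to\lambda$.
\end{enumerate}
Moreover, if $0\leq\lambda<n-2$, there is $c>0$ such that the double covers can be chosen with $|\lambda_1(\hat M_j)-\lambda|\leq\vol(\hat M_j)^{-c}$ for all large $j$.
\end{theorem}

\begin{cor}
In every commensurability class of closed arithmetic hyperbolic $n$-manifolds of type I, each point of $[0,n-2]$ is a limit of bass notes of manifolds whose volumes tend to infinity.
\end{cor}

Our second theorem controls several eigenvalues at once. Put
\[
\ell(a)=a(n-1-a).
\]
This function increases from $0$ to $n-2$ on $[0,1]$, and $\ell(\frac12)=\frac{2n-3}{4}$.

\begin{theorem}\label{several}
Let $0\leq a_1\leq\cdots\leq a_r<1$, and assume $a_1+a_2\geq1$ if $r\geq2$. With $M_j$ as above, there are connected covers $\hat M_j\to M_j$ of degree $2^r$ such that
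\[
\lambda_i(\hat M_j)\to\ell(a_i)\quad(1\leq i\leq r),\qquad \lambda_{r+1}(\hat M_j)\to n-2.
\]
In particular, every finite nondecreasing sequence in $[\frac{2n-3}{4},n-2)$ is a limit of initial segments of positive spectra.
\end{theorem}

When the volume tends to infinity, a limit of bass notes is at most $(n-1)^2/4$. We do not decide whether the numbers in $(n-2,(n-1)^2/4]$ occur. By Theorem~\ref{main}, they cannot occur for covers of the $M_j$.

The only automorphic input is the bound $\lambda_1(M(I))\geq n-2$ of Bergeron--Clozel \cite{BC}, which relies on Arthur's classification. With the older bound $\frac{2n-3}{4}$ of Burger--Sarnak \cite{BS} in its place, our proof still gives every point of $[0,\frac{2n-3}{4}]$.

\subsection{Outlines of proofs}
Start with two disjoint copies of $M=M(I)$. Cutting both along an embedded totally geodesic hypersurface $W$ and regluing crosswise produces a double cover. The operation can be repeated along further hypersurfaces, even if they cross, and each repetition multiplies the monodromy $\chi\colon\pi_1(M)\to\{\pm1\}$ by the character dual to $W$.

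If $W$ has a wide tubular neighborhood, eigenfunctions with eigenvalue below $n-2$ have little mass near $W$. Hence one regluing moves such eigenvalues very little. The main task is to force them upwards. We let $W$ range over the lifts of a single hypersurface which is almost equidistributed in a fixed base manifold. Crofton's formula then computes the average effect of a regluing, and shows that it pushes all low eigenvalues up at a definite rate. A potential function selects, at each step, a hypersurface which does at least as well as the average. We stop when the lowest twisted eigenvalue reaches its target.

\subsection{Some histories and motivations}
Colin de Verdi\`ere \cite{CdV} prescribes any finite part of the spectrum in dimension at least $3$ by varying the Riemannian metric. Mostow rigidity leaves no such freedom for hyperbolic metrics. Millson's hypersurfaces \cite{Mi} and Randol's cyclic covers \cite{Ran} give arithmetic manifolds with arbitrarily small bass note. The value $n-2$ appears in the work of Burger--Li--Sarnak \cite{BLS}, and Lemma~\ref{upper} is a geometric form of their observation. For $n\geq4$, we know of no earlier result which fills the range between these two values.

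The closest works are \cite{Ma} and \cite{HP}. Magee interpolates between a disconnected double cover of a surface and a double cover with nearly optimal gap, by switching along closed geodesics. The idea of moving the bass note in small steps through double covers is taken from there. Alon--Wei \cite{AlW} prove an analogous theorem for regular graphs. For surfaces, the far end of the interpolation comes from random covers, as in Hide--Magee \cite{HM}, and every double cover can be reached by switching. Neither fact is available to us. Magee--Thomas \cite{MT} obtain nearly optimal gaps for flat unitary bundles in higher dimensions, but those bundles need not come from covers. We therefore construct the path of covers directly.

The search for a good signing goes back to Bilu--Linial \cite{BL} for graphs. Our potential is a trace of a matrix exponential, estimated by the Golden--Thompson inequality as in Ahlswede--Winter \cite{AW} and Wigderson--Xiao \cite{WX}.

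\medskip
\textbf{Outline.} Section~\ref{prelim} provides the hypersurfaces. Section~\ref{average} computes the effect of regluing on an averaging operator. Section~\ref{constr} constructs the covers and proves Theorems~\ref{main} and~\ref{several}.

\section{Preliminaries}\label{prelim}

\subsection{Arithmetic manifolds}\label{arith}
Let $k\neq\mathbb Q$ be a totally real number field with ring of integers $\cO$. Let $\langle\cdot,\cdot\rangle$ be a symmetric bilinear form on $k^{n+1}$ with coefficients in $\cO$. We assume that it has signature $(n,1)$ and that all its nontrivial Galois conjugates are positive definite. Write $f(v)=\langle v,v\rangle$. For a nonzero ideal $I\subset\cO$, set
\[
\Gamma(I)=\{\gamma\in \mathrm{SO}(f,\cO)\cap\mathrm{SO}(f,\mathbb R)^\circ:\gamma\equiv1\bmod I\},\qquad M(I)=\Gamma(I)\backslash\hn .
\]
Since $n\geq4$, every closed arithmetic manifold of type I is commensurable with one of these. We fix $I_0$ such that $\Gamma_0=\Gamma(I_0)$ is torsion-free, and consider only ideals $I\subset I_0$. Note that
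\begin{equation}\label{index}
[\Gamma_0:\Gamma(I)]\leq|I|^{(n+1)^2}.
\end{equation}

\begin{theorem}[Bergeron--Clozel \cite{BC}]\label{bc}
For $n\geq4$, we have $\lambda_1(M(I))\geq n-2$.
\end{theorem}

A hyperplane $V\subset\hn$ is \emph{rational} if $V=v^\perp$ with $v\in\cO^{n+1}$ and $f(v)>0$. The vectors in $\Gamma_0v$ are integral and have bounded nontrivial conjugates. Hence the orbit $\Gamma_0V$ is locally finite, and projects to a closed immersed totally geodesic hypersurface. Rational hyperplanes are dense, so they form infinitely many $\Gamma_0$-orbits.

\subsection{Tubular neighborhoods of totally geodesic hypersurfaces}

\begin{lem}\label{collar}
Let $\cH$ be a $\Gamma_0$-orbit of rational hyperplanes. If $|I|$ is large, then $d(V,\gamma V)>\log|I|$ whenever $V\in\cH$, $\gamma\in\Gamma(I)$ and $\gamma V\neq V$.
\end{lem}

\begin{proof}
Write $V=v^\perp$, where $f(v)$ is the same for all $V\in\cH$. The vector $u=\gamma v-v$ is nonzero and has entries in $I$. Since $f$ is anisotropic, $f(u)$ is a nonzero element of $I^2$, so its norm is at least $|I|^2$ in absolute value. For each nontrivial embedding $\sigma$ of $k$ we have $0<f(u)^\sigma\leq4f(v)^\sigma$. Thus $|f(u)|\geq c|I|^2$ with $c=c(\cH)>0$.

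Now $f(u)=2f(v)-2\langle v,\gamma v\rangle$, so $|\langle v,\gamma v\rangle|/f(v)\geq c'|I|^2-1$. Once this ratio exceeds $1$, it equals $\cosh d(V,\gamma V)$. The lemma follows.
\end{proof}

Let $t$ be the signed distance to a hyperplane $V$. The metric of $\hn$ is $dt^2+\cosh^2t\,g_V$, and a direct calculation shows that
\begin{equation}\label{w}
w_V=(\cosh t)^{-(n-2)}\quad\text{satisfies}\quad\Delta w_V=(n-2)w_V .
\end{equation}

\begin{lem}\label{upper}
As $|I|\to\infty$, we have $\vol(M(I))\to\infty$ and $\lambda_1(M(I))\to n-2$.
\end{lem}

\begin{proof}
By Lemma~\ref{collar}, $M(I)$ contains a cover of a fixed closed hypersurface, embedded with a tubular neighborhood of width $\frac12\log|I|$. So the volume tends to infinity.

Since $n\geq4$, the function \eqref{w} and its derivative are square integrable against $\cosh^{n-1}t\,dt$. Given $\epsilon>0$, some compactly supported function of $|t|$ therefore has Rayleigh quotient less than $n-2+\epsilon$. Transplant it to the tubular neighborhood. Its support occupies a proportion of $M(I)$ which tends to $0$, so subtracting its mean changes the Rayleigh quotient by $o(1)$. Thus $\limsup\lambda_1(M(I))\leq n-2$. Theorem~\ref{bc} gives the lower bound.
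\end{proof}

\subsection{The equidistribution}
The following is the standard consequence of Ratner's measure classification \cite{Ra} and the theorem of Mozes--Shah \cite{MS} for the subgroup $\mathrm{SO}(n-1,1)^\circ$.

\begin{theorem}\label{ms}
In a closed hyperbolic $n$-manifold, the normalized volume measures of pairwise distinct closed immersed totally geodesic hypersurfaces converge to the Liouville measure on the bundle of tangent hyperplanes.
\end{theorem}

For a locally finite family $\cH$ of hyperplanes, let $N_\cH(x,y)$ be the number of members of $\cH$ which separate $x$ from $y$. We always take $x$ and $y$ off the hyperplanes.

\begin{lem}\label{crofton}
Given $L,\tau>0$, there are a $\Gamma_0$-orbit $\cH$ of rational hyperplanes and a number $\rho>0$ such that
\[
|N_\cH(x,y)-\rho\, d(x,y)|\leq\rho\tau\qquad\text{whenever }d(x,y)\leq L.
\]
\end{lem}

\begin{proof}
By Crofton's formula, the invariant measure $\mathfrak m$ on the space of hyperplanes can be normalized so that the hyperplanes meeting a segment have measure equal to its length. Take pairwise distinct orbits $\cH_i$. Lifting Theorem~\ref{ms} to $\hn$, we obtain $\rho_i>0$ such that $\rho_i^{-1}$ times the counting measure of $\cH_i$ converges vaguely to $\mathfrak m$. The set of hyperplanes meeting a segment or a ball is relatively compact and has $\mathfrak m$-null boundary. Hence $\rho_i^{-1}N_{\cH_i}(x,y)\to d(x,y)$ for each pair $(x,y)$.

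It remains to see that the convergence is uniform. Modulo $\Gamma_0$, the pairs with $d(x,y)\leq L$ form a compact set, which has a finite $s$-net for each $s>0$. If $x,y$ are within $s$ of $x',y'$, a hyperplane separating exactly one of the two pairs meets the $s$-ball about $x'$ or about $y'$. Such hyperplanes have $\mathfrak m$-measure $O(s)$. Taking $s$ small and then $i$ large proves the lemma.
\end{proof}

\section{Averaging operators and regluing}\label{average}

\subsection{Averaging operators}
Let $\Gamma\leq\Gamma_0$ have finite index, let $M=\Gamma\backslash\hn$, and let $\chi\colon\Gamma\to\{\pm1\}$ be a character. Denote by $L^2(\chi)$ the Hilbert space of real functions with $u(\gamma x)=\chi(\gamma)u(x)$, with the $L^2$ norm on a fundamental domain. Let $\lambda_0(\chi)\leq\lambda_1(\chi)\leq\cdots$ be the eigenvalues of $\Delta$ on $L^2(\chi)$. If $\chi$ is nontrivial, the spectrum of the double cover $\ker\chi\backslash\hn$ is the union of these numbers and the spectrum of $M$.

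Fix $T\geq1$, and let $b_T(x,y)$ be the indicator function of $d(x,y)\leq T$. Write
\[
(x|y)_z=\tfrac12\bigl(d(x,z)+d(y,z)-d(x,y)\bigr).
\]
Let $K$, $K_1$, $K_2$ be the integral operators with the respective kernels
\[
b_T(x,y),\qquad b_T(x,y)\,d(x,y),\qquad\int_{\hn}b_T(x,z)\,b_T(z,y)\,(x|y)_z\,dz .
\]
These kernels are invariant under isometries. By Selberg's principle \cite{Se}, each operator multiplies a Laplace eigenfunction on $\hn$ by a scalar depending only on the eigenvalue. For the eigenvalue $\ell(a)$, we denote the three scalars by $h(a)$, $h_1(a)$, $h_2(a)$. They can be computed on the spherical function
\[
\varphi_a(s)=\frac1{\vol(S^{n-1})}\int_{S^{n-1}}\bigl(e^{s}\sin^2\tfrac\alpha2+e^{-s}\cos^2\tfrac\alpha2\bigr)^{-a},
\]
where $\alpha$ is the angle to a fixed direction.

\begin{lem}\label{kernel}
The function $h$ has negative derivative on $[0,1]$. On eigenfunctions with eigenvalue at least $n-2$, the scalar by which $K$ acts has absolute value at most $h(1)$. There is $C_0=C_0(n)$ such that for all $a\in[0,1]$,
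\[
C_0^{-1}e^{(n-1-a)T}\leq h(a)\leq C_0e^{(n-1-a)T},\qquad h_2(a)\leq C_0h(a)^2 .
\]
Given $\eta\in(0,1)$, for all large $T$ we also have $(1-\frac\eta2)Th\leq h_1\leq Th$ on $[0,1]$.
\end{lem}

\begin{proof}
For $s>0$, the function $a\mapsto\varphi_a(s)$ is strictly convex on $\mathbb R$ and symmetric about $\frac{n-1}2>1$. Also $|\varphi_a|\leq\varphi_{\operatorname{Re}a}$ for complex $a$. Since $h(a)$ is the integral of $\varphi_a$ over a ball of radius $T$, the first two claims follow.

For $a\in[0,1]$ we have $e^{-as}\leq\varphi_a(s)\leq Ce^{-as}$, because $\sin^{-2}\frac\alpha2$ is integrable on $S^{n-1}$ when $n\geq4$. This gives the bounds on $h$. It also shows that the ball of radius $(1-\frac\eta4)T$ contributes a proportion of $h(a)$ which tends to $0$ as $T\to\infty$, uniformly in $a$. The bounds on $h_1$ follow.

Finally, fix $x$. Then
\[
h_2(a)=\iint b_T(x,z)\,b_T(z,y)\,(x|y)_z\,\varphi_a(d(x,y))\,dy\,dz .
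\]
Put $s=d(x,z)$, $s'=d(z,y)$ and $g=(x|y)_z$, and let $\alpha$ be the angle at $z$. The law of cosines gives $\cosh d(x,y)\geq\sin^2\frac\alpha2\cosh(s+s')$, so $e^{2g}\leq2\sin^{-2}\frac\alpha2$. Moreover,
\[
\varphi_a(d(x,y))\leq Ce^{-a(s+s'-2g)}\leq C\varphi_a(s)\varphi_a(s')e^{2g}.
\]
For $n\geq4$, the resulting bound on $ge^{2g}$ is integrable on $S^{n-1}$. Integrating in polar coordinates about $z$, and then about $x$, yields $h_2\leq C_0h^2$.
\end{proof}

The operator $K$ is compact and self-adjoint on $L^2(\chi)$. Let $\mu_0(\chi)\geq\mu_1(\chi)\geq\cdots$ be its positive eigenvalues, continued by zeros if necessary. By Lemma~\ref{kernel},
\begin{equation}\label{dict}
\mu_i(\chi)=h(a)\iff\lambda_i(\chi)=\ell(a)\qquad(0\leq a<1),
\end{equation}
and every eigenvalue of $K$ above $h(1)$ arises in this way.

\subsection{Cutting and regluing along one hypersurface}
Let $\cH$ be a $\Gamma_0$-orbit of rational hyperplanes, and let $\cW$ be the set of $\Gamma$-orbits in $\cH$. Assume in the rest of this section that $R\geq2T$ and that
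\begin{equation}\label{sep}
\text{distinct hyperplanes in the same }W\in\cW\text{ are at distance }>2R.
\end{equation}
Thus each $W$ projects to an embedded hypersurface of $M$.

Choose a base point $o$ off the hyperplanes, and put $\varsigma_W(x)=(-1)^{N_W(o,x)}$. Then $\varsigma_W(\gamma x)=\chi_W(\gamma)\varsigma_W(x)$ for a character $\chi_W$ of $\Gamma$. Regluing a double cover along $W$ replaces $\chi$ by $\chi\chi_W$.

Multiplication by $\varsigma_W$ is an isometry $L^2(\chi\chi_W)\to L^2(\chi)$. By \eqref{sep}, $N_W(x,y)\in\{0,1\}$ when $d(x,y)\leq T$. Hence this isometry carries $K$ to
\[
K+D_W,\qquad\text{where $D_W$ has kernel }-2\,b_T(x,y)\,N_W(x,y).
\]

Let $U_s$ be the closed $s$-neighborhood of the union of the hyperplanes in $W$. The operator $D_W$ is self-adjoint, and the functions in its range are supported in $U_T$. We call an orthogonal projection $\Pi$ of $L^2(\chi)$ \emph{low} if its range is spanned by eigenfunctions of $K$ with eigenvalues at least $2h(1)$. By \eqref{dict}, these have Laplace eigenvalues below $n-2$. Set
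\[
J=\lfloor R/T\rfloor-1,\qquad\delta=2^{-J}.
\]

\begin{lem}\label{local}
We have $\|D_W\|\leq2h(1)$. If $\Pi$ is low and $u$ is supported in $U_T$, then $\|\Pi u\|\leq\delta\|u\|$. Consequently $\|D_W\Pi\|\leq2h(1)\delta$.
\end{lem}

\begin{proof}
On $U_R$, define a $\Gamma$-invariant function $w$ by $w=w_V$ on the $R$-neighborhood of each $V\in W$. By \eqref{w}, $Kw_V=h(1)w_V$.

Suppose $s+T\leq R$. If $x\in U_{s+T}$, $y\in U_s$ and $d(x,y)\leq T$, then \eqref{sep} shows that $x$ and $y$ have the same nearest hyperplane in $W$. So the Schur test with the function $w$ shows that $K$ maps functions supported in $U_s$ to functions supported in $U_{s+T}$, with norm at most $h(1)$. The same test gives $\|D_W\|\leq2h(1)$.

If $u$ is supported in $U_T$, we can apply this estimate $J$ times, and obtain $\|K^Ju\|\leq h(1)^J\|u\|$. On the other hand, $\|K^Ju\|\geq(2h(1))^J\|\Pi u\|$. This proves the second claim. The third follows by applying the second to the range of $D_W$ and taking adjoints.
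\end{proof}

\subsection{The average over all hypersurfaces}

\begin{lem}\label{drift}
Let $\eta\in(0,1)$ and let $T$ be large in terms of $n$ and $\eta$. Let $\cH$ and $\rho$ be given by Lemma~\ref{crofton} with $L=2T$ and $\tau=(h(1)/h(0))^2$. There is $C_1=C_1(n)$ such that, for every $\Gamma$ satisfying \eqref{sep}, every $\chi$ and every low $\Pi$,
\begin{gather}
-2\rho T(1+\eta)K\Pi\ \leq\ \sum_{W\in\cW}\Pi D_W\Pi\ \leq\ -2\rho T(1-\eta)K\Pi,\label{first}\\
\sum_{W\in\cW}\Pi D_W^2\Pi\ \leq\ C_1\rho K^2\Pi .\label{second}
\end{gather}
\end{lem}

\begin{proof}
The kernel of $\sum_WD_W$ is $-2b_TN_\cH$. A ball of radius $T$ has volume $h(0)$, so
\[
\Bigl\|\sum_WD_W+2\rho K_1\Bigr\|\leq2\rho\tau h(0)\leq2\rho h(1).
\]
On the range of $\Pi$ we have $2h(1)\leq K\leq\eta TK$ and $(1-\frac\eta2)TK\leq K_1\leq TK$. This proves \eqref{first}.

Suppose that $x$ and $y$ are within $T$ of $z$. By \eqref{sep}, a hyperplane of $W$ separating $z$ from $x$ and one separating $z$ from $y$ must coincide. Therefore $\sum_WN_W(x,z)N_W(z,y)$ counts the hyperplanes of $\cH$ which separate $z$ from both $x$ and $y$. This number equals
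\[
\tfrac12\bigl(N_\cH(x,z)+N_\cH(y,z)-N_\cH(x,y)\bigr),
\]
which is within $\frac32\rho\tau$ of $\rho\,(x|y)_z$. Hence
\[
\Bigl\|\sum_WD_W^2-4\rho K_2\Bigr\|\leq6\rho\tau h(0)^2=6\rho h(1)^2 .
\]
On the range of $\Pi$ we have $K_2\leq C_0K^2$ and $h(1)^2\leq K^2/4$. This proves \eqref{second} with $C_1=4C_0+2$.
\end{proof}

\section{Constructions}\label{constr}

Theorems~\ref{main} and~\ref{several} are both deduced from the following proposition. Its proof occupies Sections~\ref{setup}--\ref{choose}.

\begin{prop}\label{lift}
Fix $m\geq1$, $a\in[0,1)$, $b\in(0,1]$ and $0<\epsilon<\min\{b,1-a\}$. There is $c>0$ such that the following holds when $|I|$ is large. If $\Gamma\leq\Gamma(I)$ has index at most $m$ and $\lambda_1(\Gamma\backslash\hn)\geq\ell(b)$, then $\Gamma$ has a nontrivial character $\chi\colon\Gamma\to\{\pm1\}$ with
\[
\ell(a)<\lambda_0(\chi)\leq\ell(a)+|I|^{-c},\qquad\lambda_1(\chi)\geq\ell\bigl(\min\{a+b,1\}-\epsilon\bigr).
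\]
\end{prop}

\subsection{The choice of constants}\label{setup}
Put $\eta=\epsilon/4$, $p=1-3\eta$ and $a'=\min\{a+b,1\}-\epsilon$. Note that $a<a'<1$. We will keep $\mu_1$ below twice a threshold which decreases with $\mu_0$, namely
\[
\vartheta(\mu)=\max\bigl\{h(1-\eta),\ h(b)\,(\mu/h(0))^{p}\bigr\}.
\]
Choose $T$ so large that Lemma~\ref{drift} applies, that $\eta T\geq4C_1+2$, and that
\begin{equation}\label{T}
h(1-\eta)\geq8h(1),\qquad2\vartheta(h(a))\leq h(a'),\qquad\mu\geq8\vartheta(\mu)\ \text{ for }h(a)\leq\mu\leq h(0).
\end{equation}
This is possible by the bounds on $h$ in Lemma~\ref{kernel}. Indeed, the second condition holds for large $T$ because $\min\{1-\eta,\,b+pa\}>a'$. The third holds because $a<1-\eta$ and $3\eta a<b$.

Now fix $\cH$ and $\rho$ as in Lemma~\ref{drift}, and only then let $|I|$ be large. By Lemma~\ref{collar}, condition \eqref{sep} holds with $R=\frac12\log|I|$. Thus $\delta\leq4|I|^{-c_1}$ with $c_1=(\log2)/(2T)$. Set
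\[
d=m|I|^{(n+1)^2},\qquad\beta=4\log d .
\]
Then $\beta\delta\to0$ as $|I|\to\infty$. By \eqref{index}, $|\cW|\leq[\Gamma_0:\Gamma]\leq d$.

The kernel of $K$ on $M\times M$ is bounded in terms of $\Gamma_0$ and $T$, and its absolute value has integral at most $h(0)$ in each variable. So the squared Hilbert--Schmidt norm of $K$ is $O(d)$. It follows that
\begin{equation}\label{rank}
\rank\Pi\leq C_2d\qquad\text{for every low }\Pi,
\end{equation}
where $C_2$ depends only on $\Gamma_0$ and $T$.

Call a character $\chi$ \emph{active} if
\[
\mu_0(\chi)\geq h(a)\qquad\text{and}\qquad\mu_1(\chi)\leq2\vartheta(\mu_0(\chi)).
\]
In the next two subsections we fix an active $\chi$, and write $\mu_0=\mu_0(\chi)$ and $\vartheta=\vartheta(\mu_0)$. By \eqref{T} and Lemma~\ref{local},
\begin{equation}\label{sizes}
\mu_0\geq8\vartheta,\qquad\vartheta\geq8h(1),\qquad\|D_W\|\leq\vartheta/4 .
\end{equation}
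Let $\psi$ be a unit eigenfunction of $K$ for $\mu_0$. In these two subsections, implied constants depend only on $n$.

\subsection{The lowest Laplace eigenvalue}
Define $y_W$ by $\mu_0(\chi\chi_W)=(1+y_W)\mu_0$.

\begin{lem}\label{top}
We have $|y_W|\leq\delta$ and
\[
-2\rho T(1+\eta)\leq\sum_Wy_W\leq-\rho,\qquad\sum_Wy_W^2=O(\delta^2\rho).
\]
\end{lem}

\begin{proof}
Put $x_W=\langle\psi,D_W\psi\rangle/\mu_0$ and $z_W=\|D_W\psi\|/\mu_0$. Testing $K+D_W$ on $\psi$ gives $y_W\geq x_W$. For $u=t\psi+u'$ with $u'\perp\psi$, we use
\[
2t\langle D_W\psi,u'\rangle\leq4\mu_0z_W^2t^2+\tfrac14\mu_0\|u'\|^2
\]
to obtain
\[
\langle u,(K+D_W)u\rangle\leq\mu_0(1+x_W+4z_W^2)\,t^2+\bigl(\tfrac14\mu_0+\tfrac94\vartheta\bigr)\|u'\|^2 .
\]
By \eqref{sizes}, the first coefficient is at least $\frac{31}{32}\mu_0$ and the second is at most $\frac{17}{32}\mu_0$. Hence
\[
x_W\leq y_W\leq x_W+4z_W^2 .
\]

Lemma~\ref{local} gives $z_W\leq\delta/32$. Since $D_W\psi$ is supported in $U_T$, it also gives $|x_W|\leq\delta z_W$. Thus $|y_W|\leq2\delta z_W\leq\delta$. Applying Lemma~\ref{drift} to the projection onto $\psi$, we find
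\[
-2\rho T(1+\eta)\leq\sum_Wx_W\leq-2\rho T(1-\eta),\qquad\sum_Wz_W^2\leq C_1\rho .
\]
The lemma follows, since $T(1-\eta)\geq\eta T\geq4C_1+2$.
\end{proof}

\subsection{The remaining eigenvalues}
For any character $\xi\colon\Gamma\to\{\pm1\}$, define
\[
\Psi(\xi)=\sum_{\substack{i\geq1\\ \mu_i(\xi)>\vartheta(\mu_0(\xi))}}\exp\Bigl(\frac{\beta\,\mu_i(\xi)}{\vartheta(\mu_0(\xi))}\Bigr).
\]

\begin{lem}\label{rest}
If $|I|$ is large, then
\[
\frac1{|\cW|}\sum_W\Psi(\chi\chi_W)\leq\Psi(\chi)+C_2\,d\,e^\beta .
\]
\end{lem}

\begin{proof}
Let $P$ be the spectral projection of $K$ for the interval $[\vartheta/4,2\vartheta]$. It is low by \eqref{sizes}. If $P=0$, the traces below are zero and the same argument applies. On the range of $P$, consider the operators
\[
A=K/\vartheta,\qquad F_W=P\bigl(D_W/\vartheta+4D_W^2/\vartheta^2\bigr)P .
\]
Thus $\frac14\leq A\leq2$.

\emph{Step 1: reduction to the range of $P$.}
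Write $u\perp\psi$ as $u=u'+u''$ with $u'=Pu$. Since $\chi$ is active, $\langle u'',Ku''\rangle\leq\frac\vartheta4\|u''\|^2$. We also have $\|D_W\|\leq\vartheta/4$ and
\[
2\langle D_Wu',u''\rangle\leq\tfrac4\vartheta\|D_Wu'\|^2+\tfrac\vartheta4\|u''\|^2 .
\]
Therefore
\[
\vartheta^{-1}\langle u,(K+D_W)u\rangle\leq\langle u',(A+F_W)u'\rangle+\tfrac34\|u''\|^2 .
\]
By the min-max principle, if $i\geq1$ and $\mu_i(\chi\chi_W)>\frac34\vartheta$, then $\mu_i(\chi\chi_W)/\vartheta$ is at most the $i$-th largest eigenvalue of $A+F_W$.

\emph{Step 2: the change of threshold.}
If $\vartheta=h(1-\eta)$, put $\kappa_W=0$ for all $W$. Otherwise put $\kappa_W=(1+y_W)^{-p}-1$. In both cases,
\[
\vartheta(\mu_0(\chi\chi_W))\geq\vartheta/(1+\kappa_W).
\]
By Lemma~\ref{top}, $\kappa_W=O(\delta)$ and
\begin{equation}\label{kappa}
\sum_W\kappa_W\leq2\rho Tp(1+\eta)+O(\delta^2\rho),\qquad\sum_W\kappa_W^2=O(\delta^2\rho).
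\end{equation}
In particular, the new threshold exceeds $\frac34\vartheta$. So Step 1 gives
\begin{equation}\label{dominate}
\Psi(\chi\chi_W)\leq\tr e^{\beta(A+E_W)},\qquad E_W=\kappa_WA+(1+\kappa_W)F_W .
\end{equation}

\emph{Step 3: the mean and variance of $E_W$.}
Let $u$ be in the range of $P$. The function $(1+4D_W/\vartheta)D_Wu$ is supported in $U_T$ and has norm at most $2\|D_Wu\|$. By Lemma~\ref{local},
\[
\|F_Wu\|\leq2\delta\|D_Wu\|/\vartheta .
\]
Hence $\|F_W\|=O(\delta)$, and \eqref{second} gives $\|\sum_WF_W^2\|=O(\delta^2\rho)$. Together with \eqref{kappa}, this yields
\[
\|E_W\|=O(\delta),\qquad\Bigl\|\sum_WE_W^2\Bigr\|=O(\delta^2\rho).
\]
Next, Lemma~\ref{drift} and $A^2\leq2A$ give
\[
\sum_WF_W\leq\rho\bigl(-2T(1-\eta)+8C_1\bigr)A .
\]
We have $\kappa_WF_W\leq\frac12(\kappa_W^2+F_W^2)$ and $p(1+\eta)-(1-\eta)\leq-\eta$. Using \eqref{kappa} again,
\[
\sum_WE_W\leq\rho(-2\eta T+8C_1)A+O(\delta^2\rho)\leq-\rho+O(\delta^2\rho).
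\]

\emph{Step 4: the trace.}
Since $\beta\delta\to0$, for large $|I|$ we have $\|\beta E_W\|\leq1$ and
\[
\sum_W(\beta E_W+\beta^2E_W^2)\leq0 .
\]
The Golden--Thompson inequality states that $\tr e^{X+Y}\leq\tr(e^Xe^Y)$ for symmetric matrices $X,Y$ \cite[Section IX.3]{Bh}. Combining it with $e^x\leq1+x+x^2$ for $|x|\leq1$, we get
\[
\frac1{|\cW|}\sum_W\tr e^{\beta(A+E_W)}\leq\frac1{|\cW|}\sum_W\tr\bigl(e^{\beta A}(1+\beta E_W+\beta^2E_W^2)\bigr)\leq\tr e^{\beta A}.
\]
The eigenvalues of $A$ which exceed $1$ contribute $\Psi(\chi)$ to the last trace. The others contribute at most $e^\beta\rank P$. Now apply \eqref{rank} and \eqref{dominate}.
\end{proof}

\subsection{Choosing the hypersurfaces}\label{choose}

\begin{proof}[Proof of Proposition~\ref{lift}]
Put $Z=d^3e^\beta$, and define the potential
\[
\Phi(\chi)=Z\log\mu_0(\chi)+\Psi(\chi).
\]
Suppose that $\chi$ is active. By Lemmas~\ref{top} and~\ref{rest}, and since $\log(1+y)\leq y$ and $|\cW|\leq d$,
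\[
\frac1{|\cW|}\sum_W\Phi(\chi\chi_W)-\Phi(\chi)\leq-\frac{Z\rho}{d}+C_2de^\beta=de^\beta(C_2-\rho d).
\]
This is negative when $|I|$ is large. So for every active $\chi$, there is $W$ with $\Phi(\chi\chi_W)<\Phi(\chi)$.

For the trivial character, $\mu_0=h(0)$ and $\mu_1\leq h(b)\leq\vartheta(h(0))$, by the hypothesis on $\lambda_1(\Gamma\backslash\hn)$. It is therefore active, and its potential is $Z\log h(0)$. Starting from it, we reglue along a hypersurface which decreases $\Phi$, and repeat as long as the character is active. There are finitely many characters, so we reach a first character $\chi$ which is not active.

The previous character was active, so Lemma~\ref{top} gives $\mu_0(\chi)\geq(1-\delta)h(a)\geq h(1)$. Since $\Phi$ has decreased,
\[
\Psi(\chi)\leq Z\log\frac{h(0)}{h(1)}\leq d^4e^\beta=e^{2\beta}
\]
for large $|I|$. This forces $\mu_1(\chi)\leq2\vartheta(\mu_0(\chi))$. Thus $\chi$ fails to be active only because $\mu_0(\chi)<h(a)$. Using \eqref{T}, we conclude that
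\[
(1-\delta)h(a)\leq\mu_0(\chi)<h(a),\qquad\mu_1(\chi)\leq2\vartheta(h(a))\leq h(a').
\]
In particular $\chi$ is nontrivial. The derivative of $h$ is continuous and negative on $[0,1]$. So \eqref{dict} turns these inequalities into
\[
\ell(a)<\lambda_0(\chi)\leq\ell(a)+C\delta,\qquad\lambda_1(\chi)\geq\ell(a'),
\]
with $C$ independent of $I$. The proposition follows with $c=c_1/2$.
\end{proof}

\subsection{Proofs of Theorems~\ref{main} and~\ref{several}}

\begin{proof}[Proof of Theorem~\ref{main}]
Clearly (2) implies (3). Eigenfunctions lift to covers, so $\lambda_1(\hat M_j)\leq\lambda_1(M_j)$. Thus (3) implies (1) by Lemma~\ref{upper}.

Let $\lambda=\ell(a)$ with $a\in[0,1)$. By Theorem~\ref{bc}, Proposition~\ref{lift} applies to $\Gamma(I_j)$ with $m=b=1$. For large $j$ it gives a character $\chi$ with $\lambda<\lambda_0(\chi)\leq\lambda+|I_j|^{-c}<n-2$. All positive eigenvalues of $M_j$ are at least $n-2$. Hence the double cover defined by $\chi$ has bass note $\lambda_0(\chi)$. By \eqref{index}, the error is at most a negative power of the volume. This proves (2) and the last assertion for $\lambda<n-2$. The case $\lambda=n-2$ follows by a diagonal argument.
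\end{proof}

\begin{proof}[Proof of Theorem~\ref{several}]
Fix $\epsilon>0$ smaller than $1-a_r$, and also smaller than $a_1$ if $r\geq2$. For large $j$, we construct a tower of double covers
\[
M_j^{(r)}\to\cdots\to M_j^{(1)}\to M_j^{(0)}=M_j
\]
by applying Proposition~\ref{lift} $r$ times, with $m=2^r$.

At the first step we take $(a,b)=(a_1,1)$. At step $i\geq2$ we take $(a,b)=(a_i,a_1)$. In each case $a+b\geq1$. So step $i$ adds one eigenvalue in $(\ell(a_i),\ell(a_i)+|I_j|^{-c}]$, and all the other added eigenvalues are at least $\ell(1-\epsilon)$. In particular, each $M_j^{(i)}$ has bass note at least $\ell(a_1)$, which is the hypothesis needed for the next step.

It follows that $\lambda_i(M_j^{(r)})\to\ell(a_i)$ for $i\leq r$, and that for large $j$,
\[
\ell(1-\epsilon)\leq\lambda_{r+1}(M_j^{(r)})\leq\lambda_1(M_j).
\]
Let $\epsilon\to0$ by a diagonal argument, and apply Lemma~\ref{upper}.
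\end{proof}

\subsection{Some questions}

\begin{q}
Is every point of $(n-2,(n-1)^2/4]$ a limit of bass notes of closed hyperbolic $n$-manifolds? By the proof of Lemma~\ref{upper}, such a sequence cannot contain embedded totally geodesic hypersurfaces with arbitrarily wide tubular neighborhoods.
\end{q}

\begin{q}
Does Theorem~\ref{several} hold, for covers of some degree, without the condition $a_1+a_2\geq1$? Does Theorem~\ref{main} have an analogue for arithmetic manifolds which contain no totally geodesic hypersurface?
\end{q}

\end{document}
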